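\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\dd}{\mathsf d}
\newcommand{\nn}{\mathsf n}
\newcommand{\vs}{\varsigma}

\begin{document}
\title[Degenerate diffusions on convex sets]{On uniqueness and strong solutions for degenerate diffusions on arbitrary convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the martingale problem for a diffusion on a closed convex set is well posed if the covariance is smooth, the drift is locally Lipschitz and the positive maximum principle holds strictly. The boundary need not have any regularity, and the covariance may degenerate in any way. At positive times the process visits only points near which the state space is a manifold with corners. From these points, in particular from all interior points, the associated stochastic differential equation has a unique strong solution for a natural, always non-empty class of square roots of the covariance.

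Applications include Wishart equations with state-dependent coefficients which reach the boundary of the cone, and uniqueness in law of polynomial diffusions on every convex state space for an open dense set of admissible drifts.
\end{abstract}
\maketitle

\section{Introduction}
Extending work of Bru \cite{Bru}, Mayerhofer, Pfaffel and Stelzer \cite{MPS} constructed global strong solutions of stochastic differential equations (SDEs) such as
\begin{equation}\label{wishart}
dX_t=\sqrt{X_t}\,dB_t\,Q+Q^\top dB_t^\top\sqrt{X_t}+H(X_t)\,dt
\end{equation}
on the cone $S_m^+$ of positive semidefinite $m\times m$ matrices. They assume an inward drift of size $(m+1)Q^\top Q$, which keeps $X$ in the region where the coefficients are locally Lipschitz. Weak solutions exist already for a drift of size $(m-1)Q^\top Q$, see \cite{CFMT}, and \cite[Section 5]{MPS} asks what happens in between.

Behind this lies a basic question about degenerate diffusions. Consider
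\begin{equation}\label{L}
Lf=\tfrac12\tr(a\nabla^2f)+b\cdot\nabla f
\end{equation}
with smooth $a$ and Lipschitz $b$. If $a$ is positive semidefinite on all of $\R^n$, then $\sqrt a$ is locally Lipschitz and $L$ determines the process \cite[Section 5.2]{SV}. In most models of finance and population genetics, however, $a$ is positive semidefinite only on a convex state space $D$. Does $L$ still determine the process?

The known answers need additional structure. Ethier \cite{Ethier} treated Wright--Fisher covariances. Perturbation methods cover orthants \cite{ABBP,BP} and manifolds with corners \cite{EM,EP} when $a$ is elliptic apart from a prescribed vanishing at the faces. For polynomial diffusions, Filipovi\'c and Larsson \cite[Section 4]{FL} obtain uniqueness in law if $a$ grows linearly, if $n=1$, or under a hierarchical condition. With jumps, uniqueness can fail even for polynomial processes \cite{KK}. Pathwise uniqueness at an attainable boundary has been proved on the ball and some smooth domains above a drift threshold \cite{Swart,DeB,LP}, and for special systems \cite{GM,XX}.

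In the present paper we give a positive answer for \emph{every} convex set and \emph{every} smooth covariance. The positive maximum principle is necessary and sufficient for solutions to exist from all points. We assume only that it holds strictly, which can always be achieved by adding an arbitrarily small mean reversion. For Lipschitz drifts, strictness cannot be omitted (Remark \ref{sharp}). Several of the works above allow non-strict drifts in their respective settings, and those cases are not contained in our result.

The proof rests on a trichotomy for boundary points, read off from the first derivative of $a$. Two of the three types are never hit, by a version of the McKean argument used in \cite{Bru,MPS}. At the third type the noise forces $D$ to be a manifold with corners, and there we compare two solutions directly. A version of this analysis which is uniform over scales then handles processes started at singular points.

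Section \ref{setup} fixes notation. Section \ref{results} states the main result, Theorem \ref{main}, together with its consequences for \eqref{wishart} and for polynomial diffusions. The proof occupies Section \ref{proofs}, and Section \ref{final} lists what remains open.

\section{Notation and general set-up}\label{setup}
Throughout, $D\subset\R^n$ is closed and convex with non-empty interior. The symmetric matrix function $a$ is $C^\infty$ on $\R^n$ and $a\succeq0$ on $D$. The drift $b$ is locally Lipschitz, and $|a(p)|+|b(p)|^2\le C(1+|p|^2)$ on $D$.
\begin{itemize}
\item $\Gamma(f)=\nabla f^\top a\nabla f$ and $\delta(p)=1\wedge\operatorname{dist}(p,\partial D)$. The open ball of radius $s$ about $0$ is $U_s$. The positive constants $c,C$ may change from line to line.
\item A \emph{solution} is a continuous $D$-valued solution of the martingale problem for $L$.
\item A \emph{normal} at $p\in D$ is a vector $\ell$ with $\ell\cdot(p'-p)\ge0$ for all $p'\in D$. A boundary point is \emph{regular} if it has only one unit normal. Regular points are dense in the boundary.
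\item $L$ is \emph{strictly admissible} if for each compact set there is $\varepsilon>0$ such that, for $p$ in this set and $f\in C^2$,
\begin{equation}\label{A}
f|_D\text{ has a local minimum at }p\quad\Longrightarrow\quad Lf(p)\ge\varepsilon|\nabla f(p)|.
\end{equation}
It is \emph{admissible} if \eqref{A} holds with $\varepsilon=0$.
\end{itemize}
We use the following standard facts.
\begin{enumerate}
\item[(F1)] Solutions exist from all points of $D$ if and only if $L$ is admissible (\cite[Theorem 4.5.4]{EK}, \cite{ABI}).
\item[(F2)] A $C^2$ matrix function which is positive semidefinite on an open set has a locally Lipschitz square root there, with local constants controlled by its $C^2$ norm \cite[Theorem 5.2.3]{SV}. The map $S\mapsto\sqrt{SS^\top}$ is Lipschitz \cite{AY}. If $f\ge0$ and $|\nabla^2f|\le h$ on $U_s$ and $f(0)\le hs^2/2$, then $|\nabla f(0)|^2\le2hf(0)$ (Glaeser's inequality).
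\item[(F3)] The local flow of a smooth vector field which is orthogonal to all normals preserves $D$ in both time directions \cite{Brezis}. We call such a field \emph{tangent}.
\item[(F4)] Let $P_w$, $w\in\Omega\subset\R^l$ bounded, be polynomials of degree at most $5$ with bounded coefficients and $|\partial^\alpha(P_w-P_{w'})(w)|\le C|w-w'|^{6-|\alpha|}$. Then some $C^{5,1}$ function, with norm controlled by these bounds, has Taylor polynomial $P_w$ at each $w\in\Omega$ (Whitney; \cite[Chapter VI, Theorem 4]{Stein}).
\end{enumerate}
Let $\ell$ be a normal at $p$ and $f=\ell\cdot(\,\cdot-p)$. Applying \eqref{A} to $f-tf^2$ and letting $t\to\infty$ gives
\begin{equation}\label{tangent}
a(p)\ell=0 .
\end{equation}
Thus all the fields $a(\cdot)\xi$, $\xi\in\R^n$, are tangent.

\begin{definition}
A \emph{corner chart} is a system of local $C^5$ coordinates $(x,y)\in\R^k\times\R^{n-k}$, $k\ge0$, in which $D=\{x_1,\dots,x_k\ge0\}$ and $\Gamma(x_i)=x_ig_i$ on $D$ with continuous $g_i>0$. The set of points of $D$ covered by corner charts is denoted by $D_c$. It contains the interior of $D$.

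A measurable matrix function $\sigma$ with $\sigma\sigma^\top=a$ on $D$ is a \emph{regular root} if every point of $D_c$ has a corner chart in which the rows of $\sigma$ become
\[
\sqrt{x_1}\,\vs_1,\ \dots,\ \sqrt{x_k}\,\vs_k,\ \vs_{k+1},\ \dots,\ \vs_n,
\]
with all $\vs_i$ Lipschitz functions of $(\sqrt{x_1},\dots,\sqrt{x_k},y)$.
\end{definition}

\section{Statement of the main results}\label{results}
\subsection{Wishart equations which reach the boundary}
We begin with the case that motivated the paper. The matrix $Q$ may depend on the state and may be singular.

\begin{corollary}
Let $Q$ be smooth and $H$ locally Lipschitz, with $|Q(x)|^2+|H(x)|\le C(1+|x|)$ on $S_m^+$. Suppose that
\begin{equation}\label{gind}
v^\top H(x)v>(m-1)|Q(x)v|^2\qquad\text{whenever }x\in S_m^+,\ xv=0,\ v\ne0 .
\end{equation}
Then \eqref{wishart}, with $Q=Q(X_t)$, has an $S_m^+$-valued weak solution from every $x\in S_m^+$, and this solution is unique in law. Almost surely $\operatorname{rank}X_t\ge m-1$ for all $t>0$. If $x$ is positive definite, there is a pathwise unique global strong solution.
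\end{corollary}
\begin{proof}
We apply Theorem \ref{main} below. The covariance form $u\mapsto4\tr(uxuQ^\top Q)$ is smooth in $x$. Let $f$ have a local minimum at a boundary point $x=N^\top N$, where $N\in\R^{(m-1)\times m}$. Then $u=\nabla f(x)\succeq0$ and $xu=0$. With $Q=Q(x)$, the Laplacian of $Z\mapsto f((N+ZQ)^\top(N+ZQ))$ at $0$ is nonnegative. This says that $Lf(x)\ge\tr(u(H(x)-(m-1)Q^\top Q))$, so \eqref{A} follows from \eqref{gind} by compactness.

At corank two or more the cone of normals is not polyhedral, so such matrices are not in $D_c$. Near a matrix of corank one, the least eigenvalue $\lambda$ and its unit eigenvector $v$ are smooth, and so is $\sqrt x-\sqrt\lambda\,vv^\top$. The noise of $\lambda$ is $2\sqrt\lambda\,v^\top dB\,Qv$. Hence the root in \eqref{wishart} is regular.
\end{proof}

\subsection{The general uniqueness result}
\begin{theorem}\label{main}
Let $L$ be strictly admissible on the closed convex set $D$.
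\begin{enumerate}
\item[(i)] From every $p\in D$ there is exactly one solution law $\PP_p$. The family $(\PP_p)$ is strong Markov and weakly continuous in $p$.
\item[(ii)] Under each $\PP_p$, almost surely, $X_t\in D_c$ for all $t>0$, and $X$ spends zero Lebesgue time on $\partial D$.
\item[(iii)] Regular roots of size $n\times n$ exist. For every regular root $\sigma$ and every $p\in D_c$, the SDE
\[
dX_t=\sigma(X_t)\,dB_t+b(X_t)\,dt,\qquad X_0=p,
\]
has a pathwise unique global strong solution in $D$.
\end{enumerate}
\end{theorem}

For example, (iii) applies to $dX=\sqrt{2(1-|X|^2)}\,dB+c(\theta-X)\,dt$ on the unit ball for all $c>0$ and $|\theta|<1$. In \cite{DeB} this equation is treated for $\theta=0$ and $c>2(\sqrt2-1)$.

\begin{remark}\label{sharp}
The theorem is false for merely admissible $L$. On $\R_+\times\R$ consider $dx=|y|\,dt$, $dy=\sqrt x\,dB$, which has the zero solution. While $x$ grows from $u$ to $2u$, the time spent in $\{|y|\ge u^{2/3}\}$ is at most $u^{1/3}$. It\^o's formula for $\phi(y/u^{2/3})$, with $\phi\in C_c^\infty$ and $\phi''=2$ on $[-1,1]$, bounds the mean of the remaining time by $Cu^{1/3}$. So solutions from $(2^{-j},0)$ reach $x=1$ in bounded mean time. A weak limit point is a non-zero solution from the origin.
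\end{remark}

\subsection{Polynomial diffusions}
\begin{corollary}
Let $L$ be admissible, $p_*$ an interior point of $D$ and $\lambda>0$. Then Theorem \ref{main} holds for the drift $b(p)+\lambda(p_*-p)$.

In particular, let the entries of $a$ be polynomials of degree at most two, and let $\mathcal B$ be the convex set of affine drifts for which solutions exist from all points of $D$. Then the interior of $\mathcal B$ is dense in $\mathcal B$, and the martingale problem is well posed for every drift in this interior.
\end{corollary}
\begin{proof}
Every normal $\ell$ at $p$ satisfies $\ell\cdot(p_*-p)\ge\delta(p_*)|\ell|$, which gives the first claim. For the second, interior is understood in the affine hull of $\mathcal B$, so density holds by convexity. By (F1), this hull contains the direction $p\mapsto p_*-p$. Hence, for $b$ in the interior, $b-\lambda(p_*-\cdot)\in\mathcal B$ for small $\lambda$, and the first claim applies.
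\end{proof}
No moment determinacy is assumed here, and $D$ need not be compact or semialgebraic.

\section{Proofs}\label{proofs}
We first treat corners, then show that nothing else is visited, and finally deal with the remaining starting points.

\subsection{Comparison of solutions near a corner}
\begin{lemma}\label{root}
There is a regular root of size $n\times n$.
\end{lemma}
\begin{proof}
In a corner chart $a$ is $C^4$. By \eqref{tangent}, its $i$-th row is divisible by $x_i$ for $i\le k$, and $a_{il}$ is divisible by $x_ix_l$ for distinct $i,l\le k$. The quotients are $C^2$. Put $r_i=\sqrt{x_i}$ and $E_0=\operatorname{diag}(r_1,\dots,r_k,1,\dots,1)$. Then $a=E_0\tilde aE_0$, where $\tilde a(r,y)$ is $C^2$ and positive semidefinite for all signs of the $r_i$. By (F2), $E_0\sqrt{\tilde a}$ is a regular root in the chart.

Regard the columns of $E_0$ as vector fields. The coordinates defining a face in two charts differ by a positive $C^4$ factor. So the frames of two charts differ by an invertible matrix which is locally Lipschitz in $(r,y)$. These matrices define a vector bundle over $D_c$, which is trivial because $D_c$ is star-shaped. Approximating a continuous global frame by means of a partition of unity, we get a frame $E$ which is locally $E_0G$ with $G$ invertible and Lipschitz in $(r,y)$. The matrix $\sigma=E(G^{-1}\tilde aG^{-\top})^{1/2}$ does not depend on the chart and is a regular root by (F2). Off $D_c$ put $\sigma=\sqrt a$.
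\end{proof}

As in \cite{Swart,DeB}, we add a boundary term to the distance between two solutions. Our term is homogeneous of degree one in their difference, and the gain comes from its quadratic variation instead of the drift.

\begin{lemma}\label{corner}
In a corner chart around the origin, let $X,X'$ solve the SDE with the same regular root and Brownian motion. There are $s,C>0$ such that
\[
\E|X_\tau-X'_\tau|^{1/2}\le C|X_0-X_0'|^{1/2}
\]
for all stopping times $\tau\le1$ up to which both stay in $\overline{U_s}$. The constants depend only on the dimensions, the size of the chart, the bounds and Lipschitz constants of $b$ and the $\vs_i$, and bounds for $1/g_i$ and $|a_{il}|/(x_ix_l)$, $i\ne l$.
\end{lemma}
\begin{proof}
For an It\^o process $Y$ write $dY=\dd Y\,dt+\nn Y\cdot dB$. Put $r_i=\sqrt{x_i}$, $z=x-x'$, $u=r-r'$, $w=y-y'$ and $\hat\vs_i=\vs_i(X)-\vs_i(X')$. Note that
\[
u_i^2\le|z_i|,\qquad u_i^2\max(x_i,x_i')\le z_i^2 .
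\]
Let $\lambda$ be large, $s=\lambda^{-2}$ and $0<\eta\le\eta_1\le s$. Only constants written $C_\lambda$ depend on $\lambda$. Define
\[
S=\sqrt{\eta_1^2+|w|^2+\lambda^2|z|^2},\quad m_i=(x_i+\eta)S,\quad F_i=\sqrt{z_i^2+m_i^2},\quad V=S+\lambda^2\sum_{i\le k}F_i .
\]
Then $S\le C$, $V\le C\lambda S$, $|\hat\vs_i|\le C(|u|+S)$ and $\nn z_i=u_i\vs_i+r_i'\hat\vs_i$. It\^o's formula gives
\[
|\nn S|\le C(\lambda|u|+S),\qquad \dd S\le C_\lambda S+C\lambda^2|u|^2/S,
\]
and therefore, since $x_i+\eta\le2\lambda^{-2}$,
\[
|\nn m_i|\le C(|u|/\lambda+S),\qquad \dd m_i\le C_\lambda S+C|u|^2/S .
\]
Next,
\begin{gather*}
\dd F_i=\frac{z_i\dd z_i+m_i\dd m_i}{F_i}+\frac{|m_i\nn z_i-z_i\nn m_i|^2}{2F_i^3},\\
m_i\nn z_i-z_i\nn m_i=-Sr_ir_i'u_i\vs_i+S\eta u_i\vs_i+m_ir_i'\hat\vs_i-z_i(x_i+\eta)\nn S .
\end{gather*}
The squares of these four terms, divided by $F_i^3$, are respectively at most
\[
CS,\qquad Ce_i,\qquad|\hat\vs_i|^2(1+1/S),\qquad(x_i+\eta)|\nn S|^2/S,
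\]
where $e_i=\eta^2S^2|z_i|/F_i^3\le1$. For the third we used $x_i'\le x_i+|z_i|$. The last two are at most $C(S+|u|^2/S)$. With $e=\sum e_i$ we obtain
\begin{equation}\label{drift}
\dd V\le C_\lambda(V+e)+C\lambda^3|u|^2/V .
\end{equation}
On the other hand,
\[
\Big|\nn V-\lambda^2\sum_i\frac{z_i}{F_i}u_i\vs_i\Big|\le C\lambda|u|+C_\lambda S .
\]
For large $\lambda$ the Gram matrix of $\vs_1,\dots,\vs_k$ is uniformly positive definite, because its off-diagonal entries are $O(r_ir_l)$. Also $u_i^2(1-z_i^2/F_i^2)=u_i^2m_i^2/F_i^2\le2x_iS^2+2\eta S\le CS^2$. Hence
\begin{equation}\label{noise}
|\nn V|^2\ge c\lambda^4|u|^2-C_\lambda V^2 .
\end{equation}
Fix $\lambda$ so large that \eqref{drift} and \eqref{noise} give
\[
\dd(V^{1/2})=\tfrac12V^{-1/2}\big(\dd V-|\nn V|^2/(4V)\big)\le C_\lambda\big(V^{1/2}+\eta_1^{-1/2}e\big).
\]
Apply Gronwall's lemma. Then let $\eta\to0$, so that $e\to0$ boundedly, and finally let $\eta_1\to0$.
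\end{proof}

\subsection{The three types of boundary points}
Since we need uniform estimates, we work with sequences of operators.

A \emph{model} is an operator \eqref{L} on a ball about $0$, with smooth $a$ and Lipschitz $b$, together with a set $D=K\times\R^{n-d}\ni0$. Here $K\subset\R^d$ is closed and convex with non-empty interior, and $a\succeq0$ and \eqref{A} hold on $D$ in the ball. Points are written $(x,y)$, and blocks of the coefficients $a^{xx},a^{xy},b^x$, and so on.

Models $\mathfrak m_j$ \emph{converge} to $\mathfrak m$ if
\begin{itemize}
\item they share the ball, $n$, $d$, $\varepsilon$ and a Lipschitz constant for the drift;
\item $a_j\to a$ uniformly with all derivatives, and $b_j\to b$ uniformly;
\item $K_j\to K$ in the sense of Kuratowski, where $K$ has non-empty interior.
\end{itemize}
The limit inherits \eqref{A}, as one sees by minimising $f+|\cdot-p|^4$ over $D_j$ near $p$. Recall that every sequence of sets in Euclidean space has a Kuratowski convergent subsequence.

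\begin{lemma}\label{straight}
Let $\mathfrak m_j\to\mathfrak m$ and $a^{xx}(0)\ne0$. After smoothly convergent changes of coordinates near $0$, the $\mathfrak m_j$ form a convergent sequence of models with $d-1$ in place of $d$.
\end{lemma}
\begin{proof}
Choose $\xi$ with $a^{xx}(0)\xi\neq0$, and let $H$ be the hyperplane orthogonal to this vector. The flow $\phi_j^t$ of $a_j^{xx}(\cdot,0)\xi$ preserves $K_j$. So $(h,t)\mapsto\phi_j^t(h)$ identifies $(K_j\cap H)\times\R$ with $K_j$ near $0$. The same holds in the limit. Thus $H$ meets the interior of $K$, and $K_j\cap H\to K\cap H$.
\end{proof}

For the rest of this subsection and in the next, let $\mathfrak m_j\to\mathfrak m$ with $0\in\partial K$ and $a^{xx}(0)=0$. Let $\mathcal C$ be the tangent cone of $K$ at $0$, let $A(x)$ be the linear part of $a^{xx}(x,0)$, and let $\beta=b^x(0)$. Dilating $x\mapsto(a^{xx},b^x)(x,0)$ shows that
\[
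\mathcal L=\tfrac12\tr(A(x)\nabla^2)+\beta\cdot\nabla
\]
satisfies \eqref{A} on $\mathcal C$. Define a commutative product on $\R^d$, and linear maps $T_\xi$, by
\[
(\xi\circ\eta)\cdot x=\xi^\top A(x)\eta,\qquad T_\xi\eta=\xi\circ\eta .
\]
The field $T_\xi^\top x=A(x)\xi$ is tangent to $\mathcal C$.

Let $x$ be a regular point of $\partial K_j$ with unit normal $\ell$. The function $\ell^\top a_j^{xx}(\cdot,y)\ell$ attains its minimum $0$ over $K_j$ at $x$. Hence
\begin{equation}\label{g}
\nabla_x(\ell^\top a_j^{xx}\ell)(x,y)=g_j(x,y)\,\ell,\qquad g_j(x,y)\ge0 .
\end{equation}
Pass to a subsequence along which the sets of these pairs $(x,\ell)$ have a Kuratowski limit $\mathcal R$, and put $R=\{t\ell:t>0,\ (0,\ell)\in\mathcal R\}$. The set $R$ is non-empty, closed in $\R^d\setminus\{0\}$, and consists of normals of $\mathcal C$ at $0$. Moreover,
\begin{equation}\label{R}
\ell\circ\ell\in\R_+\ell\quad(\ell\in R),\qquad e^{tT_\xi}R=R\quad(\xi\in\R^d,\ t\in\R).
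\end{equation}
The first property follows from \eqref{g}. For the second, the flow $\phi_j^t$ of $a_j^{xx}(\cdot,0)\xi$ maps regular points to regular points and transports their normals. If $x_j\to0$, then $\phi_j^t(x_j)\to0$ and the Jacobians tend to $e^{tT_\xi^\top}$.

The next proof imitates the Peirce decomposition of a Jordan algebra \cite{FK}, although no Jordan identity is assumed.

\begin{lemma}\label{tri}
At least one of the following holds.
\begin{enumerate}
\item[(N)] Some $\ell\in R$ has $\ell\circ\ell=0$.
\item[(T)] Some normal $e$ of $K$ at $0$ has $e\circ e=e$ and $e\cdot\beta>1/2$.
\item[(C)] $R$ consists of the rays through linearly independent vectors $\ell_1,\dots,\ell_k$, where $\ell_i\circ\ell_i=\ell_i$ and $T_{\ell_i}$ has range $\R\ell_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose (N) fails. Then each ray of $R$ contains an $\ell$ with $\ell\circ\ell=\ell$. Put $T=T_\ell$. By \eqref{R}, $\ell_s=e^{sT_\xi}\ell$ satisfies $\ell_s\circ\ell_s\in\R\ell_s$. Differentiation at $s=0$ gives $(2T^2-T)\xi\in\R\ell$ for all $\xi$. So $(T-1)(2T-1)T=0$. Thus $T$ is diagonalisable with eigenvalues in $\{0,\frac12,1\}$, and its $1$-eigenspace is $\R\ell$.

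If $\frac12$ is never an eigenvalue, every such $T_\ell$ has range $\R\ell$. Two distinct idempotents $\ell,\ell'\in R$ then have product in $\R\ell\cap\R\ell'=\{0\}$. Multiplying a linear relation by each idempotent shows that they are independent, and (C) holds.

Otherwise choose $\ell$ and $\eta\ne0$ with $T\eta=\eta/2$. Let $\alpha\ell$ and $\ell'$ be the components of $\eta\circ\eta$ for the eigenvalues $1$ and $0$. We have $e^{sT_\eta}\ell=\ell+\frac s2\eta+\frac{s^2}4\eta\circ\eta+O(s^3)$. Replace $s$ by $se^{-t/2}$, apply $e^te^{-tT}$, and let $t\to\infty$. This gives
\[
P_s:=\ell+\tfrac s2\eta+\tfrac{s^2}4\ell'\in R\qquad(s\in\R).
\]
The cone of normals contains no line, so $\ell'\ne0$. Letting $s\to\infty$ shows that $\ell'\in R$.

For $x$ in the interior of $\mathcal C$, the limits of $e^{-t}e^{tT^\top}x$ and $e^{-tT^\top}x$ as $t\to\infty$ lie in $\mathcal C$. They are eigenvectors $x_1,x_0$ of $T^\top$ for the eigenvalues $1,0$, and we normalise them by $\ell\cdot x_1=\ell'\cdot x_0=1$. Since $\ell'\cdot x_1=0$, \eqref{tangent} gives $A(x_1)\ell'=0$. Evaluating the relation $P_s\circ P_s\in\R P_s$ at $x_1$ therefore yields
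\[
P_s\circ P_s=(1+\alpha s^2/4)P_s .
\]
The coefficient of $s^4$ gives $\ell'\circ\ell'=\alpha\ell'$. As (N) fails, $\alpha>0$.

Since $P_s\cdot x\ge0$ on $\mathcal C$ for all $s$, the polynomial $F(x)=4(\ell\cdot x)(\ell'\cdot x)-(\eta\cdot x)^2$ is nonnegative on $\mathcal C$. It vanishes with non-zero gradient at $x_0$ and $x_1$. Using $\ell\circ\ell'=0$ and \eqref{A},
\[
0<\mathcal LF(x_0)=4\ell\cdot\beta-1,\qquad0<\mathcal LF(x_1)=4\ell'\cdot\beta-\alpha .
\]
So $e=\ell+\ell'/\alpha$ satisfies (T).
\end{proof}

In case (C) the faces behave like centre manifolds of tangent fields. We use the usual polynomial approximation of such manifolds \cite{Carr}.

\begin{lemma}\label{faces}
In case (C), for all large $j$, the model $\mathfrak m_j$ has a corner chart on a fixed neighbourhood of $0$. The $C^5$ norms of the chart and its inverse, and the functions $1/g_i$, are bounded uniformly in $j$. The image of $0$ tends to the origin.
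\end{lemma}
\begin{proof}
Choose linear coordinates in which $\ell_i$ is the $i$-th unit vector, and let $\eta$ be small. There is $s\le\eta$ such that, for large $j$, every regular point $x'\in\partial K_j\cap U_s$ has a normal $\ell$ with $i$-th entry $1$ and $|\ell-\ell_i|\le\eta$, for exactly one $i$. We say that $x'$ has class $i$. Each class contains points tending to $0$ as $j\to\infty$.

\emph{Step 1: Lipschitz faces.} Let $\varphi_i(x)$ be the infimum of $\ell\cdot(x-x')$ over class $i$. Then $\varphi_i=x_i-h_i$, where $h_i$ is an $\eta$-Lipschitz function of the other $d-1$ coordinates, and $\varphi_i(0)\to0$. In $U_s$ we have $K_j=\{\min_i\varphi_i\ge0\}$. Indeed, the segments from an exterior point to interior points cross an open piece of the boundary, and a regular point of this piece separates the exterior point from $K_j$.

The map $(\varphi_1,\dots,\varphi_k,x_{k+1},\dots,x_d)$ is a small Lipschitz perturbation of the identity, and so is a bi-Lipschitz homeomorphism. Consequently the face $F_i=K_j\cap U_s\cap\{\varphi_i=0\}$ has three properties.
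\begin{itemize}
\item The regular points of class $i$ form a dense subset of $F_i$.
\item A point $x\in K_j$ near $0$ lies within $2\varphi_i(x)$ of $F_i$.
\item For $x\in F_i\cap U_{s/4}$ and $t\le s/2$, the projection of $F_i$ along $\ell_i$ contains a ball of radius $ct$ within distance $t$ of the projection of $x$.
\end{itemize}

\emph{Step 2: Taylor expansions.} Let $x'\in U_{s/4}$ have class $i$ and normal $\ell$. The tangent field $V=a_j^{xx}(\cdot,0)\ell$ vanishes at $x'$. Use the coordinates $u=\ell\cdot(x-x')$ and $w$, the vector $x-x'$ without its $i$-th entry. The derivative of $V$ at $x'$ is within $C\eta$ of $T_{\ell_i}^\top$, which vanishes on $\ell_i^\perp$. Together with \eqref{g}, this gives
\[
\dot u=gu+O(u^2+|w|^2),\qquad\dot w=Gw+O(|u|+|w|^2),\qquad|g-1|+|G|\le C\eta .
\]
For small $\eta$, the map $P\mapsto gP-\nabla P\cdot Gw$ has a uniformly bounded inverse on homogeneous polynomials of degrees $2,\dots,5$. Solving degree by degree, we find a polynomial $P(w)$ with terms of these degrees and bounded coefficients, such that $f=u-P(w)$ has $Vf=O(|w|^6)$ on $\{f=0\}$. Thus on $U_s$
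\[
Vf=\lambda f+O(|w|^6),\qquad\text{with a function }\lambda=g+O(s)\ge\tfrac12 .
\]
Follow the flow from another point $x$ of class $i$ with $|w_0|<s/4$, until the time $t_*\le\infty$ at which $|w|=s/4$. The normal moves continuously, so the trajectory keeps class $i$. On $F_i$ we have $|u|\le2\eta|w|$. Hence $|w_t|\le e^{C\eta t}|w_0|\le e^{t/24}|w_0|$, and
\[
|f(x)|\le Ce^{-t_*/2}+C\int_0^{t_*}e^{-t/2}|w_t|^6\,dt\le C_s|w_0|^6 .
\]
So on the whole projection of $F_i$, the function $h_i$ differs by at most $C_s|w|^6$ from a polynomial attached to $x'$.

\emph{Step 3: the chart.} Compare the polynomials of two such points on one of the balls from Step 1. By equivalence of norms on polynomials they satisfy the hypothesis of (F4). We get $\tilde h_i$, bounded in $C^{5,1}$ uniformly in $j$, such that $f_i=x_i-\tilde h_i$ vanishes on $F_i\cap U_{s/4}$. On a smaller fixed ball $|\nabla\tilde h_i|\le2\eta$. Therefore $|f_i-\varphi_i|\le6\eta\varphi_i$ on $K_j$ near $0$.

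In the coordinates $(f_1,\dots,f_k,x_{k+1},\dots,x_d)$, the set $K_j$ is thus locally contained in $\{f_1,\dots,f_k\ge0\}$, and $\partial K_j$ misses the connected set $\{f_1,\dots,f_k>0\}$. So $K_j=\{f_1,\dots,f_k\ge0\}$ locally. Finally, $\Gamma(f_i)$ vanishes on the face by \eqref{tangent}, and its $x$-gradient near $0$ is close to $\ell_i\circ\ell_i=\ell_i$. Hence $\Gamma(f_i)=f_ig_i$ with $g_i\ge1/2$ near $0$.
\end{proof}

\subsection{McKean's argument for a family of functions}
In cases (T) and (N) we replace the determinant used in \cite{MPS} by an average of negative powers, modelled on the characteristic function of a convex cone \cite{FK}. Put $\rho=\tr a_j^{xx}$.

\begin{lemma}\label{barrier}
In cases (T) and (N) there are a ball $U$ about $0$ and constants $c,C,q>0$ with the following property. For all large $j$ there is a continuous function $\psi\ge c\delta$ on $D_j\cap U$ such that
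\begin{equation}\label{bar}
\E\int_0^\tau\psi(X_t)^{-1/2}dt\le C,\qquad\E\exp\Big(c\int_0^\tau\frac{dt}{\psi(X_t)}\Big)\le C\psi(X_0)^{-q}
\end{equation}
for every solution, where $\tau$ is the minimum of $1$ and the exit time from $U$. The function $r=\rho+\psi$ is Lipschitz in $x$ and $\sqrt r$ is Lipschitz in $y$, uniformly in $j$, and $r(0)\to0$. Moreover:
\begin{itemize}
\item in case (T), $\psi\le C\rho$;
\item in case (N), $\psi(x,y)\le C|x-x'|$ for every regular $x'\in\partial K_j$ with $|x'|+g_j(x',0)\le c$.
\end{itemize}
\end{lemma}
\begin{proof}
We construct a compact convex set $\mathcal F$ of functions and $q>\dim\mathcal F$ such that, on $D_j\cap U$,
\begin{equation}\label{F}
f\ge c\delta,\qquad\Gamma(f)\le\alpha f,\qquad Lf\ge\tfrac{q+1}2\alpha+c\qquad(f\in\mathcal F)
\end{equation}
for some constant $\alpha$. Then we put $\psi=\min_{\mathcal F}f$. Let $\eta$ be small.

In case (T), $\mathcal F$ consists of the single function $f=e^\top a_j^{xx}e+\eta\rho$. In the limit model the first term vanishes at all points $(0,y)$ and has gradient $e$ at $0$. So, near $0$ and for large $j$,
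\[
|\nabla_xf-e|+|\nabla_yf|+|\nabla_y^2f|\le C\eta,\qquad Lf\ge e\cdot\beta-C\eta .
\]
Since $f\ge0$ on $D_j$, the gradient estimate gives $f\ge c\delta$. Glaeser's inequality gives $|\nabla_yf|^2\le C\eta f$ on a smaller ball. There
\[
\Gamma(f)^{1/2}\le(e^\top a_j^{xx}e)^{1/2}+C\eta\rho^{1/2}+C(\eta f)^{1/2}\le(1+C\sqrt\eta)f^{1/2}.
\]
As $e\cdot\beta>1/2$, \eqref{F} holds for small $\eta$ and $q$.

In case (N), let $U=U_{\eta^2}$, and let $\mathcal F$ be the closed convex hull of the functions
\[
f(x)=\ell\cdot(x-x')+\eta^{-1}|x-x'|^2,
\]
where $x'$ is regular with unit normal $\ell$, $|x'|\le\eta^2$ and $g_j(x',0)\le\eta$. By (N) there are such points tending to $0$. Clearly $\dim\mathcal F\le d+1$ and $f\ge\delta$. On $D_j\cap U$ and for large $j$ we have $|a_j^{xx}|\le C\eta^2$. By \eqref{g} and Taylor's formula,
\[
\ell^\top a_j^{xx}\ell\le C\eta\,\ell\cdot(x-x')+C|x-x'|^2 .
\]
Hence $\Gamma(f)\le C\eta f$. Also $Lf\ge\varepsilon-C\eta$, by \eqref{A} at $x'$. These inequalities pass to convex combinations. So \eqref{F} holds with $q=d+2$ for small $\eta$.

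The regularity of $r$ follows from the construction and (F2). It remains to prove \eqref{bar}. Let $\mu$ be the uniform distribution on $\mathcal F$. For $s>0$ put $\psi_s=\psi+s$ and $\Psi=\int(f+s)^{-q}\mu(df)$. At any point, a homothety of $\mathcal F$ about a minimiser gives
\[
\mu(f+s\le t\psi_s)\le t^{\dim\mathcal F}\mu(f+s\le2\psi_s),\qquad t\ge1 .
\]
Since $q>\dim\mathcal F$, it follows that $\Psi\le C\psi_s^{-q}\mu(f+s\le2\psi_s)$. By \eqref{F},
\[
L\Psi\le-c\int(f+s)^{-q-1}\mu(df)\le-c\Psi/\psi_s .
\]
Thus $\Psi(X_t)\exp(c\int_0^t\psi_s(X_v)^{-1}dv)$ is a supermartingale up to $\tau$, and $c\le\Psi\le\psi_s^{-q}$. By convexity, the bounded function $\Psi^{-1/(2q)}$ satisfies $L\Psi^{-1/(2q)}\ge c\psi_s^{-1/2}$. Letting $s\to0$ gives both estimates.
\end{proof}

\subsection{Uniform stability}
A \emph{coupling} from $(p,p')$ is a pair $X,X'$ of solutions in a common filtration, whose law depends measurably on $(p,p')$. We allow $X'$ to be \emph{abandoned} at a stopping time, for instance when it leaves a chart. Put $\Delta_t=1\wedge|X_t-X_t'|$ before that time and $\Delta_t=1$ from then on. We write $\|Y\|_\gamma=(\E|Y|^\gamma)^{1/\gamma}$ also for $\gamma<1$.

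\begin{definition}
Let $M\ge100$, and let $\tau$ be the minimum of $1/M$ and the exit time of $X$ from $U_{1/M}$. A model defined on $U_{2/M}$, with $|a|,|b|\le M$ there, is \emph{$M$-stable} if:
\begin{enumerate}
\item[(a)] every solution started in $U_{1/M}$ satisfies $\E\int_0^\tau\delta(X_t)^{-1/M}dt\le M$, and $X_t\in D_c$ for $0<t<\tau$;
\item[(b)] for interior $p\in U_{1/M}$ and $p'\in D$ there is a coupling up to $\tau$ with
\[
\Big\|\sup_{t\le\tau}\Delta_t\Big\|_{1/M}\le M\Delta_0\,\delta(p)^{-M}.
\]
\end{enumerate}
\end{definition}
The property persists when $M$ is increased. Up to a change of $M$, it is preserved by smooth changes of coordinates which fix $0$ and obey uniform bounds.

To concatenate couplings we must stop them at points which are not too close to the boundary.

\begin{lemma}\label{block}
In an $M$-stable model, let $|X_0|\le1/(2M)$, and put $\gamma=1/(8M^2)$. There is a randomised stopping time $\zeta<\tau$ with $\PP(\zeta\ge c)\ge1/2$ and $\|W\|_{4\gamma}\le C$, where $W=\delta(X_\zeta)^{-M}$. For the coupling in (b), with $Y=\sup_{t\le\zeta}\Delta_t$ and $\Theta=1\wedge(\Delta_0\delta(X_0)^{-M})$,
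\begin{equation}\label{YW}
\|Y\|_{4\gamma}+\|YW\|_{2\gamma}\le C\Theta .
\end{equation}
The constants depend only on $M$ and $n$.
\end{lemma}
\begin{proof}
Let $\chi=M^{-2}-|X_t|^2-t$, and let $\zeta$ be the first ring of a clock with rate $k=\chi^{-3}$. We have $(\partial_t+L)k\le C\chi^{-5}\le k^2/2+C$. Apply It\^o's formula to $k\exp(-\int k)$. It shows that the clock rings before $\chi$ vanishes, and that $\E\int k^2\exp(-\int_0^tk)\,dt\le C$. By the Cauchy--Schwarz inequality and (a),
\[
\E\,\delta(X_\zeta)^{-1/(2M)}=\E\int\delta(X_t)^{-1/(2M)}\,k\,e^{-\int_0^tk}\,dt\le C .
\]
The lower bound on $\zeta$ holds because the coefficients are bounded. Finally, \eqref{YW} follows from (b) and Cauchy--Schwarz.
\end{proof}
We call such a run up to $\zeta$ a \emph{block}. The next proof is a dimension reduction by blow-up, as used in geometric measure theory.

\begin{proposition}\label{stable}
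Every convergent sequence of models has a subsequence which is $M$-stable for a common $M$.
\end{proposition}
\begin{proof}
We use induction on $d$, for all $n$ at once.

\emph{Step 1: corners.} Suppose that $0$ is interior to the limit set, which includes $d=0$, or that case (C) holds. Then there are uniform corner charts, by Lemma \ref{faces} in the second case. Use the local root from the proof of Lemma \ref{root}. By Lemma \ref{corner}, (F1) with a cut-off and the Yamada--Watanabe theorem \cite{YW}, it has local strong solutions. Drive two of them by the same Brownian motion. Lemma \ref{corner} gives $\PP(\sup\Delta\ge t)\le C(\Delta_0/t)^{1/2}$, and hence (b).

For (a), note that $Lx_i\ge c$ near the origin, by \eqref{A}. So $L(x_i+s)^{1-\theta}\ge c(x_i+s)^{-\theta}$ for a small $\theta>0$ and all $s>0$. Integrate and let $s\to0$.

If $a^{xx}(0)\ne0$, use Lemma \ref{straight} and the induction hypothesis. This leaves the cases (T) and (N), which we prove in this order.

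\emph{Step 2: rescaling.} Take $\psi$ and $r$ from Lemma \ref{barrier}. For $p=(x_0,y_0)\in D_j$ with $r=r(p)>0$, let $\mathfrak m_{j,p}$ be the model given by $rL_j$ in the coordinates
\[
\big((x-x_0)/r,\ (y-y_0)/\sqrt r\big).
\]
Its coefficients are $a_j^{xx}/r$, $a_j^{xy}/\sqrt r$, $a_j^{yy}$, $b_j^x$ and $\sqrt r\,b_j^y$. At $p$ we have $|a_j^{xx}|\le Cr$ and $|a_j^{xy}|+|\nabla_ya_j^{xx}|\le C\sqrt r$, by positivity and Glaeser's inequality. So the new covariance and each of its derivatives are uniformly bounded on $U_1$, and the new drift is uniformly bounded and Lipschitz. Normals have no $y$-component, so $\varepsilon$ is unchanged. The new convex set contains $K_j-x_0$. Therefore every sequence $\mathfrak m_{j,p_j}$ with $j\to\infty$ and $p_j\to0$ has a convergent subsequence.

In case (T) its limit has $a^{xx}(0)\ne0$, because $\rho\ge cr$. In case (N) the rescaled sequence cannot again be of type (N). If it were, then $\rho(p_j)=o(r(p_j))$, and there would be regular points $x_j'$ within $o(r(p_j))$ of the $x$-component of $p_j$ with $g_j(x_j',0)\to0$. Here we use that $g$ is unchanged by the rescaling and Lipschitz in $y$. Lemma \ref{barrier} would give $\psi(p_j)=o(r(p_j))$, contradicting $r=\rho+\psi$.

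So in both cases the rescaled sequence falls under a case already proved. Arguing by contradiction, we obtain $M$ and a ball $U'$ about $0$ such that $\mathfrak m_{j,p}$ is $M$-stable for all large $j$ and all $p\in D_j\cap U'$ with $r(p)>0$. Increase $M$ and shrink $U'$ so that $r\le1/2$ on $U'$, every block of these models stays in $U$, and $r/r(p)\in[1/2,2]$ during a block.

\emph{Step 3: the number of blocks.} Let $\psi(X_0)>0$, and let $\tau$ be the minimum of $1/2$ and the exit time from $U'$. Cut the path into successive blocks $i=0,1,\dots$ of models $\mathfrak m_{j,p_i}$. Here $p_i$ is the first point of a fixed countable dense set for which the block starts in the rescaled ball $U_{1/(2M)}$. Put $r_i=r(p_i)$, let $\zeta_i$ be the rescaled duration, and let $\nu$ be the number of blocks started before $\tau$.

On $\{\nu>l\}$ we have $\int_0^\tau dt/\psi\ge\frac12\sum_{i<l}\zeta_i$. Given the past, each $\zeta_i$ is at least $c$ with probability at least $1/2$. So Cauchy--Schwarz and \eqref{bar} give
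\begin{equation}\label{nu}
\PP(\nu>l)\le C\psi(X_0)^{-q}e^{-cl}.
\end{equation}

\emph{Step 4: property (a).} Since $\nu<\infty$, we have $X_t\in D_c$ for $0<t<\tau$. Let $\tau'$ be the end of the last block. Summing (a) over the blocks and using \eqref{bar},
\[
\E\int_0^\tau\delta^{-1/M}dt\le M\,\E\sum_{i<\nu}r_i^{1-1/M}\le C\,\E\int_0^{\tau'}r^{-1/M}dt\le C .
\]
If $\psi(X_0)=0$, then $\psi(X_t)>0$ almost surely for almost every $t$ before $\tau$, by \eqref{bar}. Restart at such times and let $t\downarrow0$.

\emph{Step 5: property (b).} Concatenate the couplings of the blocks, and let $\Theta_i,Y_i,W_i$ refer to block $i$. After abandonment put $\Theta_i=Y_i=1$. Consecutive scales differ by a factor of at most $4$, so $\Theta_{i+1}\le CY_iW_i$. By \eqref{YW}, $\E[Y_i^\gamma;\,i<\nu]\le C^{i+1}\Theta_0^\gamma$. During block $i$ the unscaled distance $\Delta$ is at most $Y_i$. With \eqref{nu} and $\psi\ge c\delta$, we get
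\[
\PP\Big(\sup_{t\le\tau}\Delta_t>u\Theta_0\Big)\le C^lu^{-\gamma}+C\delta(X_0)^{-q}e^{-cl}.
\]
Take $l$ to be a small multiple of $\log u$. The right side is then at most $C\delta(X_0)^{-q}u^{-c}$. Since $\Theta_0\le C\Delta_0\delta(X_0)^{-M-1}$, property (b) follows with a larger $M$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}[Proof of (ii) and (iii)]
Apply Proposition \ref{stable} to a constant sequence at each point of $D$. Countably many of the resulting balls cover $D$. Restarting at rational times, property (a) gives the assertions of (ii) for \emph{every} solution.

Let two solutions of the SDE start at $p\in D_c$. If the first time after which they differ is finite, their common position at that time lies in $D_c$. Lemma \ref{corner}, applied in one of countably many corner charts, shows that they agree a little longer. This contradiction proves pathwise uniqueness. Part (iii) follows from Lemma \ref{root}, (F1) and \cite{YW}. In particular, the solution law from each point of $D_c$ is unique.
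\end{proof}

\begin{proof}[Proof of (i)]
Let $P,P'$ be solution laws from $p\notin D_c$. We couple them from a small time $t_0$ onwards. As in asymptotic coupling arguments \cite{HMS}, we shift the Brownian motion to remove the discrepancy in the noisy directions. The rest of the discrepancy will grow more slowly than the scale of the process.

\emph{Step 1: the tangent model.} Apply Lemma \ref{straight} as often as possible, and then move the kernel of $a^{yy}(0)$ into the $x$-variables. We get a model with $p=0$, $a^{xx}(0)=0$ and $a^{yy}(0)$ invertible. In the coordinates $(x/r,y/\sqrt r)$, the operators $rL$ converge as $r\to0$ to a model on $\mathcal C\times\R^{n-d}$ with drift $(\beta,0)$ and covariance
\[
\begin{pmatrix}A(x)+A_2(y)&A_1(y)\\A_1(y)^\top&a^{yy}(0)\end{pmatrix},
\]
where $A_i$ is a homogeneous polynomial of degree $i$.

The function $h=(1+|x|^2+|y|^4)^{1/2}$ satisfies $Lh\le C$ and $\Gamma(h)\le Ch$ for all the rescaled operators and their limit. This gives tightness, and $\E h(X_t)^l\le C_t^l\,l!$ for the limit. The limit operator lowers the degree of polynomials by two if $x$ has degree two and $y$ degree one. So the moments of its solutions from $0$ are determined, and they determine the marginal laws. These laws are therefore dilations of one another. By Proposition \ref{stable}(a), they do not charge the boundary.

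It follows that $X_{t_0}$ under $P$ and $X'_{t_0}$ under $P'$ can be coupled so that, after rescaling with $r=t_0$ and as $t_0\to0$,
\begin{equation}\label{start}
|X-X'|\to0\text{ in probability},\qquad|X|+1/\delta(X)\text{ is bounded in probability.}
\end{equation}

\emph{Step 2: fast and slow coordinates.} Write $x=(x^1,w)$, where $w$ lies in the largest linear subspace of $\mathcal C$. By positivity, $A(x)$ does not depend on $w$. The coordinates $x^1$ are linear combinations of normals at $0$, so the $x^1$-rows of $A_1$ and $A_2$ vanish by \eqref{tangent}. A linear positive semidefinite matrix function on a convex cone has constant kernel in the interior. So we can split $x^1=(v,z^1)$ such that, in the limit model, $z^1$ has no noise and the $(v,y)$-block of the covariance is positive definite in the interior.

Replace the coordinate $w$ by $\kappa w$, with $\kappa\in(0,1]$ to be chosen, and put $z=(z^1,\kappa w)$. To each rescaled model add an unconstrained variable $\hat z$ with
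\[
d\hat z=\kappa^{-1}(dz-\beta^z\,dt).
\]
For fixed $\kappa$, the enlarged models converge as $r\to0$, and the Lipschitz constants of their drifts tend to $0$. The $w$-components of unit normals near $0$ tend to $0$, so \eqref{A} eventually holds with $\varepsilon/2$. The limit set does not depend on $\kappa$, and the limit coefficients are polynomial in $\kappa$.

Proposition \ref{stable} and an argument by contradiction now give $M$, \emph{independent of $\kappa$}, with this property: for $r\le r(\kappa)$, the enlarged model is $M$-stable around each point with $|x|+|y|^2\le2$. From now on $\gamma,c,C$ do not depend on $\kappa$, or on the small parameters $c_0$ and $\theta$ below. Constants $C_0$ may depend on $c_0$.

\emph{Step 3: one round.} Let $\varrho=t+|x|+|y|^2$, evaluated along $X$ in unscaled coordinates. Round $i$ starts at time $t_i$. Let $r_i$ be the least integer power of $2$ that is at least the value of $\varrho$ at this time, and rescale with $r=r_i$. In these units let $\Theta_i=1\wedge(\Delta\delta(X)^{-M})$ and $Z_i=|z-z'|$ at the start of the round. The construction stops as soon as $\Theta_i>\theta$ or $\varrho\ge r_*$. The constant $r_*$ is chosen last, small in terms of $\kappa$ and $c_0$.

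First run a block of the enlarged model with $\hat z=\hat z'=0$ initially. It produces $Y$ and $W$ as in Lemma \ref{block}. Declare failure if $Y>\Theta_i^{1/2}$. Otherwise, at the end of the block,
\[
|z-z'|\le Z_i+\kappa Y .
\]
Let $\xi,\xi'$ be the positions at this time, without $\hat z$, and let $s=|\xi-\xi'|\le Y$. If $\delta(\xi)<c_0$ or $s=0$, the round ends.

Otherwise we continue for the further time $s$. On the ball of radius $c_0/2$ about $\xi$, the root $\sigma=\sqrt a$ is $C_0$-Lipschitz by (F2). By ellipticity in $(v,y)$ there is $\omega$ with $|\omega|\le C_0s$ such that $\xi'-\xi+\sigma(\xi)\omega$ has zero $(v,y)$-component. The $z$-rows of $\sigma$ are at most $C\kappa$, because the enlarged model has bounded covariance.

The laws of $(B_t)_{t\le s}$ and $(B_t+\omega t/s)_{t\le s}$ differ by at most $C_0\sqrt s$ in total variation. So there is a Brownian motion $B'$ which equals the second process outside an event of this probability. Drive $X$ by $B$ and $X'$ by $B'$. Each is continued as a solution if it leaves the ball, so both have the correct conditional laws. Declare failure on the exceptional event or if either leaves the ball. This has probability at most $C_0\sqrt s$.

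The usual Lipschitz estimates, applied to the equations driven by $B$ and $B+\omega t/s$, show the following off the failure event. The maximal distance is at most $C_0s$ in $L^2$, and
\[
X_s'-X_s=\xi'-\xi+\sigma(\xi)\omega+\mathcal E,\qquad\|\mathcal E\|_2\le C_0s^{3/2}\le C_0\theta^{1/4}Y .
\]
Thus at the end of the round $\delta(X)\ge\delta(\xi)/2$, and the \emph{whole} distance is at most
\begin{equation}\label{reset}
Z_i+C_0\kappa Y+|\mathcal E| .
\end{equation}
Without failure, $r_{i+1}/r_i\in[1/2,2]$. On failure put $r_{i+1}=r_i$ and $\Theta_{i+1}=Z_{i+1}=1$. By \eqref{YW}, the total conditional probability of failure is at most $C_0\Theta_i^{2\gamma}$.

\emph{Step 4: iteration.} Put $H_i=(r_iZ_i)^\gamma$, $G_i=(r_i\Theta_i)^\gamma$ and $\epsilon_0=C_0(\kappa^\gamma+\theta^{\gamma/4})$. Before failure, $r_iZ_i$ is the unscaled distance in $z$. Write $\E_i$ for expectation given the past at $t_i$. Step 3 and Lemma \ref{block} give
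\[
\E_iH_{i+1}\le H_i+\epsilon_0G_i,\qquad
\E_iG_{i+1}\le CH_i+\big(\epsilon_0+Cc_0^{1/(4M)}\big)G_i .
\]
For the second estimate, use \eqref{reset} on $\{\delta(\xi)\ge c_0\}$. The complement has probability at most $Cc_0^{1/(2M)}$, and there we use $\Theta_{i+1}\le CYW$ and Cauchy--Schwarz. Since $r_i\ge t_i$, the lower bound on the duration of a block also gives $\E_i[t_i/t_{i+1}]\le e^{-c}$.

Choose $\lambda\in(0,1)$ with $1+C\lambda\le e^{c\gamma/2}$. Then choose $c_0$ with $Cc_0^{1/(4M)}\le1/4$, and then $\kappa,\theta$ with $\epsilon_0\le\lambda/4$. Put $\Xi_i=H_i+\lambda G_i$. Until the construction stops, both $e^{-c\gamma i/2}\Xi_i$ and $e^{ci}t_0/t_i$ are nonnegative supermartingales. Hence, for $J>1$, with probability at least $1-2/J$ we have for all $i$ up to and including the stopping index
\begin{equation}\label{small}
t_i\ge t_0e^{ci}/J,\qquad\lambda\Theta_i^\gamma\le\Xi_it_i^{-\gamma}\le J^2e^{-c\gamma i/2}\,\Xi_0t_0^{-\gamma}.
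\end{equation}
By \eqref{start}, $\Xi_0t_0^{-\gamma}\to0$ in probability. So, with probability tending to one, the construction stops without failure because $\varrho\ge r_*$.

For $u>0$, the conditional probability that the distance exceeds $u$ during round $i$ is at most $C_u\Theta_i^\gamma$. Sum this over the rounds at whose start \eqref{small} holds. We find that the maximal distance between $X$ and $X'$, up to the time $T$ at which $\varrho$ reaches $r_*$, tends to $0$ in probability.

\emph{Step 5: conclusion.} Supply $X$ and $X'$ with their conditional pasts on $[0,t_0]$, and continue them as solutions after the construction stops. By (ii) and uniqueness from $D_c$, their laws are $P$ and $P'$. A weak limit point as $t_0\to0$ is a joint law with these marginals under which $X=X'$ on $[0,T]$. Since $T>0$, we have $X_T\in D_c$, and the law of the continuation is unique. Hence $P=P'$.

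Existence is (F1). Well-posedness implies the strong Markov property and, together with tightness, continuity in $p$ \cite[Chapter 4]{EK}.
\end{proof}

\section{Conclusion}\label{final}
We have shown that on a convex state space a smooth covariance and a strictly admissible Lipschitz drift always determine the diffusion. From interior points, strong solutions exist without boundary non-attainment. The part of the boundary which is not a smooth corner is avoided automatically, and the rest does no harm.

Three questions are not settled here. First, Remark \ref{sharp} uses a drift which is only Lipschitz. We do not know whether uniqueness in law holds on all convex sets for smooth drifts which are admissible but not strictly so. For polynomial diffusions this concerns the boundary of the set $\mathcal B$. Second, we make no claim about pathwise uniqueness from points outside $D_c$, or for roots which are not regular. Third, our argument is local and so extends to sets which are locally diffeomorphic to convex ones, but it does not cover general closed state spaces.

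\end{document}
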